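\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Av}{\operatorname{Av}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Hankel operators on trees and radial multipliers on free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $4\le p<\infty$ we characterize the radial Fourier multipliers on the non-commutative $L^p$ space of a free group by a weighted Besov norm. In particular all of them are completely bounded. The characterization fails for every $2<p<4$. For all $1<p<\infty$ we show that radial multipliers are H\"older continuous of order $\sigma(p)=\max(|\frac12-\frac1p|,3|\frac12-\frac1p|-\frac12)$, and that the projection onto the words of length at most $d$ has norm of order exactly $d^{\sigma(p)}$. Thus spherical partial sums converge in $L^p$ only when $p=2$, and $\sigma(p)$ is the critical index for Bochner--Riesz summation.
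\end{abstract}
\maketitle

\section*{Introduction}

The subject of this paper is the class of Fourier multipliers on a free group $\F_r$, $2\le r\le\infty$, whose symbol depends only on the word length. Let $L^p$ be the non-commutative $L^p$ space of the von Neumann algebra of $\F_r$. For $\varphi:\N\to\C$ put
\[\varphi(N)\lambda(g)=\varphi(|g|)\lambda(g).\]
We write $\|\varphi(N)\|_p$ for the norm of this map on $L^p$, and $\|\varphi(N)\|_{p,cb}$ for its completely bounded norm.

For $p=\infty$, computing these norms is a problem on Hankel matrices. By Haagerup, Steenstrup and Szwarc \cite{HSS}, $\varphi(N)$ is completely bounded if and only if $(\varphi(j+k)-\varphi(j+k+2))_{j,k\ge0}$ is of trace class, and Peller's theorem \cite{Pel} turns this into a Besov condition. De la Salle \cite{dlS} showed that Peller's description of the Hankel matrices in $S^p$ is unaffected by operator coefficients, and deduced the order of the norm of the projection onto them. We obtain the three corresponding results for radial multipliers on $L^p$: a Besov description, its insensitivity to operator coefficients, and the order of the norms of the natural projections.

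Fix $W\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\Z}W(2^{-j}u)=1$ for $u>0$, and define
\begin{gather*}
f_j(t)=\sum_{n\ge1}W(2^{-j}n)\varphi(n)e^{int},\\
\|\varphi\|_{\B_p}=|\varphi(0)|+\sup_{j\ge0}\,2^{-j/p}\big\|(1+2^j|\sin t|)^{1-2/p}f_j\big\|_{L^{p'}(\T)} .
\end{gather*}

\begin{thm}\label{thm:main}
Let $4\le p<\infty$. There is a constant $C$, depending only on $p$, such that for all $r\geq 2$ and all $\varphi$
\begin{equation}\label{eq:main}
C^{-1}\|\varphi\|_{\B_p}\le\|\varphi(N)\|_p\le\|\varphi(N)\|_{p,cb}\le C\|\varphi\|_{\B_p}.
\end{equation}
The range is optimal: for each $2<p<4$ there is $\varphi$ with $\|\varphi\|_{\B_p}<\infty$ such that $\varphi(N)$ is unbounded on $L^p$.
\end{thm}

By duality this also describes the multipliers for $1<p\le4/3$. The next two results hold for all exponents. Put
\[\sigma(p)=\max\Big(\Big|\frac12-\frac1p\Big|,\ 3\Big|\frac12-\frac1p\Big|-\frac12\Big),\]
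so that $\sigma(p)=\frac12-\frac1p$ for $2\le p\le4$ and $\sigma(p)=1-\frac3p$ for $p\ge4$.

\begin{thm}\label{thm:holder}
Let $1<p<\infty$. If $n\ge1$ and $m\geq0$ have the same parity, then
\[|\varphi(n)-\varphi(m)|\le C_p\,\|\varphi(N)\|_p\Big(\frac{|n-m|}{n}\Big)^{\sigma(p)} .\]
\end{thm}

So for $p\neq2$ the indicator function of a set of lengths is a multiplier only if the set is eventually periodic of period $2$.

Let $P_d$ and $S_d$ be the projections onto the words of length equal to $d$ and at most $d$. Let $B_d^\delta=(1-N^2/d^2)_+^\delta$, $d\in\N$, be the Bochner--Riesz means.

\begin{thm}\label{thm:proj}
Let $1<p<\infty$. With constants independent of $d\ge2$ and $r\geq 2$,
\[\|P_d\|_p\approx\|S_d\|_p\approx d^{\sigma(p)},\qquad
\|B_d^\delta\|_p\approx d^{\max(\sigma(p)-\delta,0)}\quad(\delta>0,\ \delta\ne\sigma(p)).\]
The completely bounded norms have the same order. If $p\ge4$ or $p\le4/3$, then $\sup_d\|B_d^{\sigma(p)}\|_p=\infty$.
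\end{thm}

In particular, for every $p\ne2$ there is $x\in L^p$ whose partial sums $S_dx$ are unbounded, and the exponent in Theorem \ref{thm:holder} is the best possible. We do not decide whether the means of order exactly $\sigma(p)$ are bounded when $4/3<p<4$.

Bo\.zejko and Fendler \cite{BF} proved, by testing on radial elements, that the $S_d$ are not uniformly bounded for $p>3$ and $p<3/2$. Radial elements give no obstruction for $3/2<p<3$, and to our knowledge this range had remained open; see also Mei and Ricard \cite{MR}, who treat the projections defined by the first letter of a word. Mei and de la Salle \cite{MdlS} obtained the complete boundedness of the Bochner--Riesz means on $L^\infty$ for $\delta>1$, which by interpolation covers $\delta>|1-2/p|$. Radial Schur multipliers on trees, and their relation to Fourier multipliers, are studied by Arhancet \cite{Arh2}.

The norm of $\B_p$ is a periodic version of the one by which Garrig\'os and Seeger \cite{GS} describe the multipliers acting on radial functions on $\R^3$. Theorem \ref{thm:main} is therefore an analogue of the theorem of Heo, Nazarov and Seeger \cite{HNS} on radial multipliers in high dimension, here with the exact range of exponents. Theorem \ref{thm:proj} contains an analogue of Fefferman's theorem on the ball \cite{Fef}. It also shows that the analogue of the Bochner--Riesz conjecture, which would predict the index $(1-3/p)_+$, is false for $2<p<4$. The true index coincides with Sogge's exponent \cite{Sog} for eigenfunctions in dimension three.

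The upper bounds come from the Hankel operators attached to the half-trees of the Cayley graph. They give a sharp estimate for the group $e^{itN}$ at $p=4$ and $p=\infty$. For the lower bounds when $p<4$, we twist the indicator function of a sphere by a phase proportional to the area under the height function of a word. The resulting element has $L^p$ norm of order $d^{1/2-1/p}$, like the $d$-th power of a circular element (see Kemp and Speicher \cite{KS}). But it also keeps the cancellation between neighbouring lengths that radial elements have, and a radial multiplier must respect this cancellation.

The first section collects the known facts that we use. The second is about Hankel operators. The three theorems are proved in the third.

\subsection*{Notation}
A polynomial is a finite sum $x=\sum x(g)\otimes\lambda(g)$ with matrix coefficients. Its norm $\|x\|_p$ is taken for the trace $\mathrm{Tr}\otimes\tau$. We put $|x|^2=x^*x$ and $x_t=e^{itN}x$, so that $(x_t)^*=(x^*)_{-t}$. The constants in $\lesssim$ and $\approx$ never depend on $r$ or on the size of the matrices. We may thus assume $r<\infty$ in upper estimates and, by restriction to a subgroup, $r=2$ in lower estimates. A radial multiplier has the same norms on $L^p$ and $L^{p'}$, so we always take $p\ge2$.

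\section{Background on radial multipliers}

\subsection{Commutative case}
In $\F_2$ let $\chi_n=\sum_{|g|=n}\lambda(g)$. The von Neumann algebra generated by these elements is that of the even functions on $\T$, the trace being given by a density comparable to $\sin^2t$. In this identification
\[3^{-n/2}\chi_n=\frac{\sin(n+1)t-\frac13\sin(n-1)t}{\sin t}\qquad(n\ge1);\]
see \cite{FP}.

\begin{lemma}\label{lem:radial}
Let $2\le p<\infty$, and let $f=\sum a_ne^{int}$ have its spectrum in $(2^{j-1},2^{j+1})$. With $v(t)=(2^{-j}+|\sin t|)^{1-2/p}$,
\[\Big\|\sum_n a_n3^{-n/2}\chi_n\Big\|_{p'}\approx\|vf\|_{L^{p'}(\T)} .\]
\end{lemma}
\begin{proof}
We may assume $j\ge3$. The left-hand side is comparable to $\||\sin t|^{1-2/p}F\|_{p'}$, where $F(t)=F_+(t)-F_+(-t)$ and $F_+=(e^{it}-\frac13e^{-it})f$. Both $F_+$ and $F$ are convolutions of $F$ with kernels that are $O(2^j(1+2^j|t|)^{-3})$. Since $v(t)\le v(t')(1+2^j|t-t'|)$, this gives
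\[\|vf\|_{p'}\approx\|vF\|_{p'}\quad\text{and}\quad\|vF\|_\infty\lesssim2^{j/p'}\|vF\|_{p'}.\]
By the second estimate, for a small $c>0$ the set $\{|\sin t|\le c2^{-j}\}$ carries at most half of $\int|vF|^{p'}$. Outside this set $v\approx|\sin t|^{1-2/p}$.
\end{proof}

\subsection{Non-commutative case}
A positive definite function on $\F_r$ with value $1$ at the identity defines a unital completely positive multiplier, which is contractive on every $L^p$. This applies to $e^{-sN}$ for $s>0$ \cite{Haa}. Put $D_s=e^{-sN}-e^{-3sN}$. We call a finite family of distinct numbers $s_j>0$ \emph{dyadic} if all the ratios $s_i/s_j$ are powers of $2$.

\begin{thm}\label{thm:known}
Let $1<p<\infty$.
\begin{enumerate}
\item[(a)] \textup{(\cite{PS,HSS})} For $|z|<1$, $\|z^N\|_{\infty,cb}\le|1-z^2|/(1-|z|^2)$.
\item[(b)] \textup{(\cite{JX})} For $s_j>0$ and positive polynomials $b_j$,
\[\Big\|\sum_je^{-s_jN}b_j\Big\|_p\le C_p\Big\|\sum_jb_j\Big\|_p.\]
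\item[(c)] \textup{(\cite[Chapter 10]{JLX}, \cite{Arh1})} On $L^p(\F_\infty)$ the operator $N$ has a completely bounded $H^\infty$ calculus on a sector of half-angle less than $\pi/2$. In particular $\|\sum_j\pm D_{s_j}\|_{p,cb}\le C_p$ for all dyadic families and all signs.
\end{enumerate}
\end{thm}

Statement (b) is the dual form of the maximal ergodic inequality for symmetric semigroups. For $2\le p<\infty$ let
\[\|(x_j)\|_{p,rc}=\max\Big(\Big\|\sum|x_j|^2\Big\|_{p/2},\Big\|\sum|x_j^*|^2\Big\|_{p/2}\Big)^{1/2}.\]
By the Khintchine inequality \cite{LP}, this is comparable to $\E\|\sum\varepsilon_jx_j\|_p$ for random signs $\varepsilon_j$. Since $\sum D_{s_j}x_j=\E(\sum\varepsilon_jD_{s_j})(\sum\varepsilon_jx_j)$, statement (c) gives, for dyadic families,
\begin{equation}\label{eq:LP}
\|(D_{s_j}x)\|_{p,rc}\lesssim\|x\|_p,\qquad\Big\|\sum_jD_{s_j}x_j\Big\|_p\lesssim\|(x_j)\|_{p,rc}.
\end{equation}

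\section{Hankel operators on the tree}

\subsection{A factorization}
The Cayley tree of $\F_r$ carries the distance $\ell(a,b)=|a^{-1}b|$. We represent a polynomial $x$ by the matrix $X=(x(a^{-1}b))_{a,b\in\F_r}$. This is a faithful $*$-representation.

For an oriented edge $\alpha$, let $\Pi_\alpha$ be the coordinate projection onto the half-tree to which $\alpha$ points. Let $\ell_\alpha$ be the diagonal matrix giving the distance to the nearer endpoint of $\alpha$. The Hankel operators of $x$ are
\[\Gamma_\alpha(x)=(1-\Pi_\alpha)X\Pi_\alpha .\]
For the group $\Z$ they are the Hankel matrices $(x(j+k+1))_{j,k\ge0}$ and $(x(-j-k-1))_{j,k\ge0}$. We use them to study the positive polynomials
\[\rho(s,t)=e^{-sN}\big(|x_t|^2\big)\qquad(s>0,\ t\in\R).\]

\begin{lemma}\label{lem:fact}
With $z=e^{-s+it}$,
\begin{equation}\label{eq:fact}
\rho(s,t)=|z^Nx|^2+(1-|z|^2)\sum_\alpha\big|\Gamma_\alpha(x)z^{\ell_\alpha}\big|^2 .
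\end{equation}
Let $\Av_s\rho$ be the mean of $\rho$ over $[s/2,2s]\times[-2s,2s]$. For $|t|\le s\le1$,
\begin{equation}\label{eq:mean}
\rho(s,0)\le C\Av_s\rho,\qquad\pm\big(\rho(s,t)-\rho(s,0)\big)\le C\frac{|t|}{s}\Av_s\rho .
\end{equation}
\end{lemma}
\begin{proof}
Given vertices $a,b,c$, let $l,j,k$ be their respective distances to their median. The $(b,c)$ entry of $\rho(s,t)$ is $\sum_aX_{ab}^*X_{ac}\bar z^jz^k$. On the right-hand side of \eqref{eq:fact}, the product $X_{ab}^*X_{ac}$ occurs in the term indexed by $\alpha$ exactly when $\alpha$ is one of the $l$ edges leading from $a$ to the median. Its total coefficient is thus
\[\bar z^jz^k\Big(|z|^{2l}+(1-|z|^2)\sum_{0\le m<l}|z|^{2m}\Big)=\bar z^jz^k .\]

For a finitely supported vector $\xi$, it follows that
\[\langle\rho(s,t)\xi,\xi\rangle=\|F_0\|^2+(1-e^{-2s})\|F_1\|^2,\]
where $F_0,F_1$ are Hilbert space valued holomorphic functions of $s-it$. By the Cauchy estimates, on $\{s\}\times[-s,s]$ the quantity $\|F_i\|^2+s^2\|F_i'\|^2$ is dominated by the mean of $\|F_i\|^2$ over the rectangle. The factor $1-e^{-2s}$ is of constant order on the rectangle, and \eqref{eq:mean} follows.
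\end{proof}

\subsection{Estimates for the group $e^{itN}$}
For $0<s\le2$ and $|t|\le\pi$ put
\[\omega_s(t)=1+|t|/s,\qquad dm_s=\omega_s(t)^2\,\frac{dt}{s}.\]

\begin{thm}\label{thm:wave}
For $2\le q\le\infty$, $0<s\le2$ and every polynomial $x$,
\[\big\|\omega_s^{-2}\rho(s,\cdot)\big\|_{L^q(m_s;L^q)}\lesssim\|x\|_{2q}^2 .\]
\end{thm}
\begin{proof}
We prove that the bilinear map $(y,x)\mapsto\omega_s^{-2}e^{-sN}(y_{-t}x_t)$ is bounded from $L^{2q}\times L^{2q}$ to $L^q(m_s;L^q)$. By bilinear complex interpolation \cite[Theorem 4.4.1]{BL}, it suffices to treat $q=\infty$ and $q=2$. At the endpoint $\infty$ we use the norm closure of the polynomials, which gives the same interpolation spaces.

\emph{The case $q=\infty$.} By polarization it is enough to bound $\rho$. Fix an end of the tree, and let $\kappa v$ be the neighbour of $v$ in the direction of this end. Let $Q_v$ be the projection onto the vertices $b$ such that $\kappa^kb=v$ for some $k\ge0$. For a vector $\xi$ put $\xi_v=z^{\ell(v,\cdot)}Q_v\xi$. Summing geometric series at each vertex gives
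\begin{equation}\label{eq:geom}
\sum_v\|\xi_v\|^2=\frac{\|\xi\|^2}{1-|z|^2},\qquad
z^{\ell(v,\cdot)}\xi=(1-z^2)\sum_{k\ge0}z^k\xi_{\kappa^kv}.
\end{equation}
If $\alpha$ goes from $\kappa v$ to $v$, then $\Gamma_\alpha(x)z^{\ell_\alpha}\xi=(1-Q_v)X\xi_v$. If $\alpha$ goes from $v$ to $\kappa v$, then $\Pi_\alpha z^{\ell_\alpha}\xi=z^{\ell(\kappa v,\cdot)}\xi-z\xi_v$, and so
\[\Gamma_\alpha(x)z^{\ell_\alpha}\xi=(1-z^2)\sum_{k\ge0}z^kQ_vX\xi_{\kappa^{k+1}v}-zQ_vX\xi_v .\]
For fixed $k$ and $u$, the projections $Q_v$ with $\kappa^kv=u$ are mutually orthogonal. Hence $\sum_v\|Q_vX\xi_{\kappa^kv}\|^2\le\sum_u\|X\xi_u\|^2$. With \eqref{eq:geom} we obtain
\[\Big((1-|z|^2)\sum_\alpha\|\Gamma_\alpha(x)z^{\ell_\alpha}\xi\|^2\Big)^{1/2}\le\Big(2+\frac{|1-z^2|}{1-|z|}\Big)\|x\|_\infty\|\xi\| .\]
Together with \eqref{eq:fact} and Theorem \ref{thm:known}(a), this gives $\|\rho(s,t)\|_\infty\lesssim\omega_s(t)^2\|x\|_\infty^2$.

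\emph{The case $q=2$.} For a family of matrices $(G_\alpha)$ put $[G_\alpha]=(\sum_\alpha\|G_\alpha\|_{S^2}^2)^{1/2}$, the sum being over the oriented edges starting at $1$. These edges represent the orbits of the free action of $\F_r$ on oriented edges. Therefore
\[[\Gamma_\alpha(x)e^{-s\ell_\alpha}]^2=[e^{-s\ell_\alpha}\Gamma_\alpha(x)]^2=\sum_g\|x(g)\|_2^2\sum_{0\le k<|g|}e^{-2sk}\lesssim\frac{\|x\|_2^2}{s}.\]
Let $Y$ be the matrix of $y$, and write $e^{-s\ell_\alpha}\Gamma_\alpha(yx)e^{-s\ell_\alpha}=G_\alpha+G'_\alpha$ with
\[G_\alpha=e^{-s\ell_\alpha}(1-\Pi_\alpha)Y\,\Gamma_\alpha(x)e^{-s\ell_\alpha},\qquad
G'_\alpha=e^{-s\ell_\alpha}\Gamma_\alpha(y)\,X\Pi_\alpha e^{-s\ell_\alpha}.\]
The preceding estimate gives
\[\sqrt s\,[G_\alpha]\lesssim\|y\|_\infty\|x\|_2,\quad\sqrt s\,[G'_\alpha]\lesssim\|y\|_2\|x\|_\infty,\quad\sqrt s\,[G_\alpha+G'_\alpha]\lesssim\|yx\|_2 .\]
By subtraction, each of the two families satisfies both of the first two bounds. Bilinear interpolation yields
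\begin{equation}\label{eq:G}
[G_\alpha]+[G'_\alpha]\lesssim s^{-1/2}\|y\|_4\|x\|_4 .
\end{equation}

Let $|w|=n$. For $0\le j\le n$, let $c_j(w)$ be the sum of the $y(a)x(a^{-1}w)$ over the vertices $a$ whose nearest point on the segment $[1,w]$ is at distance $j$ from $1$. Then
\[(y_{-t}x_t-yx)(w)=\sum_{j=0}^nc_j(w)\big(e^{i(n-2j)t}-1\big).\]
After division by $e^{it}-1$, the $m$-th Fourier coefficient of this function of $t$ is $\sum_{n-2j>m}c_j(w)$ if $m\ge0$, and $-\sum_{n-2j\le m}c_j(w)$ if $m<0$. On the other hand, if $\alpha$ is the $k$-th edge of $[1,w]$, the $(1,w)$ entries of $G_\alpha$ and $G'_\alpha$ are
\[e^{-s(n-1)}\sum_{j<k}c_j(w)\quad\text{and}\quad e^{-s(n-1)}\sum_{j\ge k}c_j(w).\]
Up to sign, every nonzero Fourier coefficient is one of these partial sums, and each of them occurs for at most two values of $m$. By Plancherel's formula and \eqref{eq:G},
\[\int_{-\pi}^\pi\|e^{-sN}(y_{-t}x_t-yx)\|_2^2\,\frac{dt}{t^2}\lesssim[G_\alpha]^2+[G_\alpha']^2\lesssim\frac1s\|y\|_4^2\|x\|_4^2 .\]
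This concludes the proof, because the measure $\omega_s^{-4}dm_s$ is at most $s\,dt/t^2$ and has mass at most $2$.
\end{proof}

\section{Radial multipliers on $L^p$}

We prove the two sides of \eqref{eq:main} in turn. We then construct the test elements needed for $2<p<4$, and deduce the remaining statements.

\subsection{Right-hand side of \eqref{eq:main}}
Let $4\le p<\infty$ and $q=p/2$. For a function $k\ge0$ on $[-\pi,\pi]$ put $|k|_s=\|sk\|_{L^{q'}(m_s)}$. Theorem \ref{thm:wave} and H\"older's inequality give
\begin{equation}\label{eq:single}
\Big\|\int k(t)\rho(s,t)\,dt\Big\|_q\lesssim|k|_s\|x\|_p^2 .
\end{equation}
For $s/2\le u\le1$ we also have
\begin{equation}\label{eq:kernel}
\int k\,\omega_s^{1/4}dt\lesssim|k|_s,\qquad|k1_{|t|>u}|_u\lesssim(s/u)^{2-3/q}|k|_s\lesssim(s/u)^{1/4}|k|_s .
\end{equation}
The first inequality holds because $\omega_s^{-7/4}$ is bounded in $L^q(m_s)$. The second holds because $\omega_u\le2(s/u)\omega_s$ for $|t|>u$.

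The main step is to sum \eqref{eq:single} over the scales without loss.

\begin{lemma}\label{lem:multi}
Let $(s_j)$ be a dyadic family in $(0,2]$, and let $|k_j|_{s_j}\le1$. Let $\rho_j$ be associated with the polynomial $x_j$. Then
\[\Big\|\sum_j\int k_j(t)\rho_j(s_j,t)\,dt\Big\|_q\lesssim\Big\|\sum_j|x_j|^2\Big\|_q .\]
\end{lemma}
\begin{proof}
Let $K$ be the best constant for families with at most $J$ members. It is finite by \eqref{eq:single}. We show that $K\lesssim1+\sqrt K$ uniformly in $J$. At most one $s_j$ exceeds $1$, so we may assume that none does. Normalize $\|\sum|x_j|^2\|_q=1$, which implies $\sum\|x_j\|_p^p\le1$.

Put $a_j=\int k_j(t)(|(x_j)_t|^2-|x_j|^2)\,dt$. Since $\int k_j\lesssim1$, Theorem \ref{thm:known}(b) reduces the problem to a bound for $\sum_je^{-s_jN}a_j$.

Let $s_j/2\le u\le1$. Then $e^{-uN}a_j=\int k_j(t)(\rho_j(u,t)-\rho_j(u,0))\,dt$. By \eqref{eq:kernel}, $\int k_j\min(1,|t|/u)\,dt\lesssim(s_j/u)^{1/4}$. Hence \eqref{eq:mean} gives
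\[\pm e^{-uN}a_j\le c_j(u):=\int_{|t|>u}k_j(t)\rho_j(u,t)\,dt+C(s_j/u)^{1/4}\Av_u\rho_j .\]
Note that $\Av_u\rho_j$ is the mean over $\theta\in[\frac12,2]$ of $\int k^u(t)\rho_j(\theta u,t)\,dt$, where $k^u=\frac1{4u}1_{[-2u,2u]}$ and $|k^u|_{\theta u}\lesssim1$. So \eqref{eq:single} and \eqref{eq:kernel} imply
\begin{equation}\label{eq:c1}
\|e^{-uN}a_j\|_q\le\|c_j(u)\|_q\lesssim(s_j/u)^{1/4}\|x_j\|_p^2 .
\end{equation}

Let $l_j$ be the largest integer with $2^{l_j}s_j\le1$, and put $u_{jl}=2^{l-1}s_j$. Since $D_ue^{-uN}=e^{-2uN}-e^{-4uN}$,
\[e^{-s_jN}a_j=e^{-2^{l_j}s_jN}a_j+\sum_{0\le l<l_j}D_{u_{jl}}b_{jl},\qquad b_{jl}=e^{-u_{jl}N}a_j .\]
By \eqref{eq:c1}, the first terms contribute at most $C\sum s_j^{1/4}\lesssim1$.

Now fix $l$, let $j$ range over the indices with $l_j>l$, and write $c_j=c_j(u_{jl})$. The families $(\theta u_{jl})_j$ are dyadic, so the definition of $K$ and \eqref{eq:kernel} give $\|\sum_jc_j\|_q\lesssim2^{-l/4}K$. As $\pm b_{jl}\le c_j$, we have $b_{jl}=c_j^{1/2}v_jc_j^{1/2}$ for some contractions $v_j$. The column with entries $b_{jl}$ is then the product of the diagonal matrix with entries $c_j^{1/2}v_j$ and the column with entries $c_j^{1/2}$. The $b_{jl}$ are self-adjoint, so H\"older's inequality and \eqref{eq:c1} give
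\[\|(b_{jl})_j\|_{q,rc}\le\Big(\sum_j\|c_j\|_q^q\Big)^{1/2q}\Big\|\sum_jc_j\Big\|_q^{1/2}\lesssim2^{-l/4}\sqrt K .\]
It remains to apply \eqref{eq:LP} in $L^q$ and to sum over $l$.
\end{proof}

Assume now that $\|\varphi\|_{\B_p}\le1$, and let $s_j=2^{-j}$. On polynomials we have
\[\varphi(N)=\varphi(0)P_0+\sum_{j\ge0}D_{s_j}e^{-s_jN}T_jD_{s_j}.\]
Here $T_j$ has symbol $\zeta(s_jn)W(s_jn)\varphi(n)$, where $\zeta\in C_c^\infty(0,\infty)$ satisfies $\zeta(u)=e^u(e^{-u}-e^{-3u})^{-2}$ on the support of $W$. By \eqref{eq:LP} it suffices to prove
\begin{equation}\label{eq:column}
\Big\|\sum_j|e^{-s_jN}T_jx_j|^2\Big\|_q\lesssim\Big\|\sum_j|x_j|^2\Big\|_q .
\end{equation}
Indeed, the inequality for the adjoints is \eqref{eq:column} for $\bar\varphi$.

Write $T_j=\int_\T\tilde f_j(t)e^{itN}dt$. The function $\tilde f_j(-t)$ is the convolution of $f_j$ with a kernel that is $O(2^j(1+2^j|t|)^{-3})$, so it satisfies the same weighted bound as $f_j$. Split the integral into the half circles centred at $0$ and at $\pi$. Since $e^{i\pi N}$ is a trace preserving automorphism, we may treat the two halves alike. We can therefore assume that $\tilde f_j$ is supported in $[-\frac\pi2,\frac\pi2]$, and the weighted bound then reads
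\[I_j:=\int(s_j|\tilde f_j|)^{p'}\omega_{s_j}^{2-p'}\,\frac{dt}{s_j}\lesssim1 .\]
Define $k_j$ by $s_jk_j=(s_j|\tilde f_j|/\omega_{s_j})^{2-p'}$. Since $(2-p')q'=p'$, we have $|k_j|_{s_j}^{q'}=\int|\tilde f_j|^2/k_j=I_j$. By the Kadison--Schwarz and Cauchy--Schwarz inequalities,
\[|e^{-s_jN}T_jx_j|^2\le e^{-s_jN}\big(|T_jx_j|^2\big)\le I_j\int k_j(t)\rho_j(s_j,t)\,dt .\]
Thus \eqref{eq:column} follows from Lemma \ref{lem:multi}.

\subsection{Left-hand side of \eqref{eq:main}}
Let $x=\sum_nW(2^{-j}n)3^{-n/2}\chi_n$ in $\F_2$. We have $\sum_n W(2^{-j}n)e^{int}=O(2^j(1+2^j|t|)^{-3})$, so Lemma \ref{lem:radial} gives $\|x\|_{p'}\lesssim2^{-j(1-3/p)}$. By the same lemma,
\[\|\varphi(N)x\|_{p'}\approx2^{-j(1-2/p)}\big\|(1+2^j|\sin t|)^{1-2/p}f_j\big\|_{p'} .\]
Hence $\|\varphi\|_{\B_p}\lesssim\|\varphi(N)\|_{p'}=\|\varphi(N)\|_p$, and \eqref{eq:main} is proved.

\subsection{Test elements for $2<p<4$}
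We work in $\F_2$ with scalar coefficients. Let $h:\F_2\to\Z$ be the homomorphism equal to $1$ on both generators. For a reduced word $g=g_1\cdots g_n$ put
\begin{gather*}
A(g)=\sum_{k=1}^nk\,h(g_k),\qquad B(g)=\sum_{k=1}^n\min(k,n+1-k)\,h(g_k),\\
\osc(g)=\max_{0\le j\le k\le n}|h(g_{j+1}\cdots g_k)| .
\end{gather*}
A \emph{random word} is a trajectory, with any initial distribution, of the Markov chain on the four letters that moves from a letter to each of the three letters other than its inverse with probability $1/3$.

\begin{lemma}\label{lem:markov}
Let $g=g_1\cdots g_n$ be a random word.
\begin{enumerate}
\item[(a)] $\E\osc(g)\lesssim\sqrt n$.
\item[(b)] There is $c_0>0$ such that for all real $\theta_k$,
\[\Big|\E\exp\Big(i\sum_k\theta_kh(g_k)\Big)\Big|\lesssim\exp\Big(-c_0\sum_k\sin^2\theta_k\Big).\]
\item[(c)] Two random words can be coupled so that their letters agree from a time $T$ on, with $\E T\lesssim1$.
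\end{enumerate}
\end{lemma}
\begin{proof}
The sequence $h(g_1\cdots g_k)+\frac12h(g_k)$ is a martingale with bounded increments, so (a) follows from Doob's inequality. Any two rows of the transition matrix have mass at least $2/3$ in common, which gives (c).

For (b), note that the transition matrix is symmetric, with a simple eigenvalue $1$ and other eigenvalues $\pm1/3$. Let $Q$ be a square root of it given by functional calculus. Let $M$ be multiplication by $e^{i\theta h}$, and let $E$ be the projection onto the constants. It suffices to prove $\|QMQ\|\le1-c_0\sin^2\theta$. For a unit vector $f$,
\[\|QMQf\|^2=1-\tfrac23\|(1-E)f\|^2-\tfrac23\|(1-E)MQf\|^2 .\]
Moreover $|\sin\theta|\,\|Ef\|=\|(1-E)MEf\|\le\|(1-E)MQf\|+\|(1-E)f\|$. Hence $|\sin\theta|\le\|(1-E)MQf\|+2\|(1-E)f\|$, and the bound follows.
\end{proof}

Fix $0<\beta\le1/2$ and an integer $d\ge4$. Let $R=\lceil C_0\sqrt d\,\rceil$, where $C_0$ is a large absolute constant, and let $L=R/\beta$. Our test elements are
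\[y_n=3^{-n/2}\sum_{|g|=n}e^{iA(g)/L}\eta(g)\lambda(g),\qquad\eta(g)=\Big(1-\frac{\osc(g)}R\Big)_+ .\]
We abbreviate $y=y_d$.

Let $|g|=2j\le2d$, and write $g=u_0v_0^{-1}$ with $|u_0|=|v_0|=j$. Define the positive measure
\[\nu_g=3^{j-d}\sum_w\eta(u_0w)\eta(v_0w)\,\delta_{2h(w)/L},\]
where $w$ runs over the words of length $d-j$ such that $u_0w$ and $v_0w$ are reduced. Its mass $\|\nu_g\|$ is at most $4/3$. Because of the factor $\eta$, it is supported in $[-2\beta,2\beta]$. Put $\nu_g=0$ for all other $g$. With $\hat\nu(k)=\int e^{ik\theta}d\nu(\theta)$, let
\[Y_k=\sum_g3^{-|g|/2}e^{iB(g)/L}\hat\nu_g(k)\lambda(g).\]
For reduced products $A(uw)=A(u)+A(w)+|u|h(w)$, and moreover $A(u_0)-A(v_0)=B(g)$. Therefore $yy^*=Y_0$.

\begin{lemma}\label{lem:moments}
We have $\|y\|_4^4\approx d$, and $\|y\|_u\le C_\beta\,d^{1/2-1/u}$ for $2\le u\le6$.
\end{lemma}
\begin{proof}
We have $\|y\|_4^4=\sum_g3^{-|g|}\|\nu_g\|^2\lesssim d$. If $0<j<d$, the sum defining $\nu_g$ has $2\cdot3^{d-j-1}$ terms, and a uniformly chosen $w$ is a random word. Hence
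\[\|\nu_g\|\ge\tfrac23\big(1-2(\osc(g)+\E\osc(w))/R\big).\]
By Lemma \ref{lem:markov}(a), if $C_0$ is large, the mean of $\|\nu_g\|$ over the sphere of radius $2j$ is at least $1/2$. So $\|y\|_4^4\gtrsim d$.

Since $\|y\|_2\lesssim1$, it remains to prove $\|y\|_6^6\le C_\beta d^2$. The function $\eta$ is positive definite. Indeed, $R\eta(g^{-1}g')$ is the number of $m\in\Z$ such that $g$ and $g'$ lie in the same connected component of $h^{-1}([m+1,m+R])$. We may therefore remove $\eta$ from the definition of $y$. Then $yy^*=\sum_{j=0}^d\gamma_jZ_j$, where $0\le\gamma_j\le4/3$ and
\[Z_j=3^{-j}\sum_{|g|=2j}e^{iB(g)/L}\lambda(g).\]
The $Z_j$ are self-adjoint, so $|\tau(Z_aZ_bZ_c)|$ is symmetric in $a,b,c$. Let $a\ge b\ge c$, $n=a-b$ and $m=b-c$.

The words that contribute to $\tau(Z_aZ_bZ_c)$ are the reduced products $uw$, $w^{-1}v$ and $(uv)^{-1}$, of lengths $2a$, $2b$ and $2c$. In particular $|w|=a+m$. Fix $u$ and $v$, for which there are $O(3^{2c})$ choices. In the total phase, the value of $h$ at the $k$-th letter from the end of $w$ has the coefficient
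\[\theta_k=\frac{\min(k,2a+1-k)-\min(k,2b+1-k)}L .\]
This equals $(2(k-b)-1)/L$ for $b<k\le a$, and $2n/L$ for $a<k\le a+m$. We sum over $w$ by Lemma \ref{lem:markov}(b), using the first range of $k$ if $n\ge L/2$ and the second if $n<L/2$. For some $c_1>0$ this gives
\[|\tau(Z_aZ_bZ_c)|\lesssim e^{-c_1L}+e^{-c_1(m+1)n^2/L^2}.\]
Summing over $n$, then over $m$ and $c$, we get
\[\|y\|_6^6\lesssim d^3e^{-c_1L}+d\sum_{m=0}^d\Big(1+\frac L{\sqrt{m+1}}\Big)\le C_\beta d^2 .\qedhere\]
\end{proof}

The next lemma expresses the cancellation between neighbouring lengths. Its point is that the error is bounded in $d$, whereas $\|Y_0\|_2\approx\sqrt d$. Put $z_k=y_{d+2k}$ if $|k|\le d/4$, and $z_k=0$ otherwise.

\begin{lemma}\label{lem:cancel}
For all $k,k'\in\Z$, with $K=1+|k|+|k'|$,
\[\|z_kz_{k'}^*-Y_{k-k'}\|_2\lesssim K^2 .\]
\end{lemma}
\begin{proof}
Since $\|Y_{k-k'}\|_2\lesssim\sqrt d$, we may assume $|k|,|k'|\le d/4$. Both elements are supported on words $g$ of even length $2j$ with $j\le d+K$, and their coefficients are $O(3^{-j})$. The $O(K)$ values of $j$ outside $[K,d-K]$ thus contribute $O(K)$ to the square of the norm.

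Let $K\le j\le d-K$. Write $g=uv^{-1}$ with $|u|=j+k-k'$ and $|v|=j-k+k'$. The coefficients of $z_kz_{k'}^*$ and of $Y_{k-k'}$ at $g$ are
\begin{align*}
&\tfrac23\,3^{-j}e^{i(A(u)-A(v))/L}\ \E\big[\eta(uw)\eta(vw)e^{2i(k-k')h(w)/L}\big],\\
&\tfrac23\,3^{-j}e^{iB(g)/L}\ \E\big[\eta(u_0w_0)\eta(v_0w_0)e^{2i(k-k')h(w_0)/L}\big].
\end{align*}
Here $w$ and $w_0$ are random words of lengths $d-j+k+k'$ and $d-j$, each starting uniformly at one of two admissible letters. We have
\[A(u)-A(v)=\sum_{m\le|u|}m\,h(g_m)+\sum_{m>|u|}(2j+1-m)h(g_m)=B(g)+O(K^2).\]
Couple $w$ and $w_0$ as in Lemma \ref{lem:markov}(c). The sequences of values of $h$ along $w$, $uw$, $vw$ are then obtained from those along $w_0$, $u_0w_0$, $v_0w_0$ by $O(K+T)$ insertions and deletions. Each such operation changes $h$ and $\osc$ by at most $1$. So the two coefficients differ by $O(3^{-j}K^2/R)$. These values of $j$ contribute $O(dK^4/R^2)=O(K^4)$ to the square of the norm.
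\end{proof}

For $\psi:\Z\to\C$ put $\hat\psi(\theta)=\sum_k\psi(k)e^{ik\theta}$ and $\|\psi\|_*=\sum_k(1+|k|)^2|\psi(k)|$.

\begin{lemma}\label{lem:test}
Let $2<p<4$ and $\|\varphi(N)\|_p\le1$. There is a probability measure $\mu$ on $[-2\beta,2\beta]$ such that, whenever $\hat\psi$ vanishes on this interval,
\[\Big|\sum_{|k|\le d/4}\big(\varphi(d+2k)-\varphi(d)\big)\psi(k)\hat\mu(k)\Big|\le C_\beta\|\psi\|_*\,d^{1/p-1/2}.\]
\end{lemma}
\begin{proof}
Let $x=\sum_k\psi(k)z_k$. Since $\int|\hat\psi|^2d\nu_g=0$ for every $g$, we have
\[\sum_{k,k'}\psi(k)\overline{\psi(k')}Y_{k-k'}=0.\]
By Lemma \ref{lem:cancel}, $\|x\|_p\le\|x\|_4=\|xx^*\|_2^{1/2}\lesssim\|\psi\|_*$.

Put $\mu=\|y\|_4^{-4}\sum_g3^{-|g|}\|\nu_g\|\,\nu_g$. By Lemma \ref{lem:cancel} again,
\[\tau(z_ky^*yy^*)=\tau(Y_kY_0^*)+O\big((1+|k|)^2\sqrt d\big),\qquad\tau(Y_kY_0^*)=\|y\|_4^4\,\hat\mu(k).\]
Let $x'=\varphi(N)x-\varphi(d)x$, and let $\Sigma$ be the sum to be estimated. Then
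\[\tau(x'y^*yy^*)=\|y\|_4^4\,\Sigma+O(\|\psi\|_*\sqrt d).\]
Since $4<3p'<6$, Lemma \ref{lem:moments} gives
\[|\tau(x'y^*yy^*)|\le2\|x\|_p\|y\|_{3p'}^3\le C_\beta\|\psi\|_*\,d^{1/2+1/p}.\]
We conclude by dividing by $\|y\|_4^4\approx d$.
\end{proof}

\subsection{H\"older continuity}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Let $\|\varphi(N)\|_p\le1$ and $\sigma=\sigma(p)$. Since $|\varphi|\le1$, only the pairs with $0<|n-m|\le n/100$ need attention, and the case $p=2$ is trivial.

Suppose first that $p\ge4$. Only the $f_j$ with $2^j\approx n$ contribute to $\varphi(n)$ and $\varphi(m)$. As $H=|n-m|$ is even, $|e^{int}-e^{imt}|\le\min(2,H|\sin t|)$. By \eqref{eq:main} and H\"older's inequality,
\[|\varphi(n)-\varphi(m)|\lesssim n^{3/p-1}\big\|\min(2,H|\sin t|)\,|\sin t|^{2/p-1}\big\|_{L^p(\T)}\lesssim(H/n)^{1-3/p}.\]

Now let $2<p<4$. Let $\Lambda$ be the least constant such that $|\varphi(n)-\varphi(m)|\le\Lambda(|n-m|/n)^\sigma$ for all pairs as in the statement. We may assume $\Lambda<\infty$, by replacing $\varphi(n)$ with $e^{-sn}\varphi(n)$ and letting $s\to0$ at the end.

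Take a smooth function $\chi$ equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Define $\psi$ by
\[\hat\psi(\theta)=(1-e^{i\theta})(1-\chi(\theta/\beta))\qquad(|\theta|\le\pi).\]
Then $\psi=\delta_0-\delta_1+\psi_\beta$ with $|\psi_\beta(k)|\lesssim\beta^2(1+\beta|k|)^{-4}$, so that $\sum_k|k|^\sigma|\psi_\beta(k)|\lesssim\beta^{1-\sigma}$. In Lemma \ref{lem:test} we have $|\hat\mu(1)|\ge\cos2\beta\ge1/2$. Consequently
\[|\varphi(d+2)-\varphi(d)|\le\Lambda'd^{-\sigma},\qquad\Lambda'=C_\beta+C\beta^{1-\sigma}\Lambda ,\]
with $C$ independent of $\beta$. Enlarging $C_\beta$, we have this for all $d\ge1$.

The endomorphism of $\F_2$ that raises both generators to the power $3^i$ is injective and multiplies lengths by $3^i$. So $\varphi(3^i\,\cdot)$ is again a multiplier of norm at most $1$, and its constant $\Lambda$ is no larger. Applying the last inequality to it, we obtain
\begin{equation}\label{eq:grid}
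|\varphi(n+2\cdot3^i)-\varphi(n)|\le\Lambda'(3^i/n)^\sigma\quad\text{whenever $3^i$ divides $n\geq1$}.
\end{equation}

Let $n-m$ be even with $0<|n-m|\le n/100$, and let $I\ge0$ be minimal with $|n-m|\le2\cdot3^I$. The multiples of $3^i$ with the parity of $n$ form a progression of step $2\cdot3^i$. Let $n_i$ and $m_i$ be its largest terms not exceeding $n$ and $m$. Then $n_0=n$, and $n_{i+1}$ is at most two steps from $n_i$. The same holds for $m$, and $n_I$ and $m_I$ are at most one step apart. For $i\le I$ all these numbers are at least $n/2$. By \eqref{eq:grid},
\[|\varphi(n)-\varphi(m)|\lesssim\Lambda'\sum_{i=0}^I(3^i/n)^\sigma\le C_p\Lambda'(|n-m|/n)^\sigma .\]
Hence $\Lambda\le C_p(C_\beta+\beta^{1-\sigma}\Lambda)$. Choosing $\beta$ small in terms of $p$ bounds $\Lambda$.
\end{proof}

We can now prove the last assertion of Theorem \ref{thm:main}. Let $2<p<4$ and $\gamma=(1-3/p)_+$. Put $\varphi(2^j)=2^{-j\gamma}$ for $j\ge0$, and $\varphi=0$ elsewhere. Then $|f_j|=2^{-j\gamma}$, so $\|\varphi\|_{\B_p}<\infty$. But $\gamma<\sigma(p)$, so $\varphi(N)$ is unbounded on $L^p$ by Theorem \ref{thm:holder}.

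\subsection{The projections and the Bochner--Riesz means}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
The lower bounds follow from Theorem \ref{thm:holder}. For $P_d$ and $S_d$ we apply it to the pair $d,d+2$. For $B_d^\delta$ we apply it to the pair $d,d-2$, where the symbol varies by an amount of order $d^{-\delta}$, and we also use $B_d^\delta1=1$.

For the upper bounds we allow $\delta=0$, with $B_d^0=S_{d-1}$. This case covers $S_d$ and $P_d$. Let $\varphi$ be the symbol of $B_d^\delta$, and write
\[\varphi=\varphi_*+\sum_w\varphi_w,\qquad\varphi_w(n)=W\big((d-n)/w\big)\varphi(n),\]
where $w$ runs over the powers of $2$ in $[1,d/8]$. The remainder $\varphi_*$ is a function of $n/d$ supported in $[0,1]$, with derivatives bounded uniformly for large $d$. So $\|\varphi_*\|_{\B_p}\lesssim1$ for $p\geq4$.

For $\varphi_w$, the function $f_j$ vanishes unless $2^j\approx d$, and $|f_j(t)|\lesssim(w/d)^\delta w(1+w|t|)^{-3}$. For $p\ge4$, Theorem \ref{thm:main} therefore gives
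\[\|\varphi_w(N)\|_{p,cb}\lesssim(w/d)^\delta\,d^{-1/p}(d/w)^{1-2/p}w^{1/p}=(w/d)^{\delta-\sigma(p)} .\]
The bound $(w/d)^{\delta-\sigma(p)}$ is obvious for $p=2$, and $\sigma(p)$ is affine in $1/p$ for $2\le p\le4$. By interpolation the bounds for $\varphi_w$ and $\varphi_*$ hold for all $p\ge2$. Summing over $w$ gives the upper estimates when $\delta\ne\sigma(p)$. The remaining case $\delta=0$, $p=2$ is trivial.

Finally let $p\ge4$, $\delta=1-3/p$ and $d=2^j$, and let $f_j$ be associated with the symbol of $B_d^\delta$. If the means were uniformly bounded, then by \eqref{eq:main} the functions
\[(d/2)^\delta e^{-idt}f_j(t)=\sum_{1\le k<d}W(1-k/d)\Big(k-\frac{k^2}{2d}\Big)^\delta e^{-ikt}\]
would be bounded in $L^{p'}(|\sin t|^{2-p'}dt)$. As $j\to\infty$ they converge as distributions to $\sum_{k\ge1}k^\delta e^{-ikt}$. On $(0,\pi)$ this limit is a function whose modulus is of order $t^{-1-\delta}$ near $0$. Since $2-p'-(1+\delta)p'=-1$, it does not belong to the weighted space, a contradiction.
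\end{proof}

\end{document}
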